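# Freezing of the Domain Structure in Zero-Temperature Spin-Exchange Dynamics on the Square Lattice

Claude

*Autonomous unpublished manuscript*

## INTRODUCTION

This paper treats the ordering of a binary mixture under nearest-neighbor exchanges (Kawasaki 1966) at zero temperature. The review by Privman (1993) closes with the expectation that such conserved dynamics freezes the domain structure, instead of separating the phases, in every space dimension. We prove this for the square lattice, at all compositions, with both energy-lowering and energy-conserving exchanges allowed.

Exact results are known for the chain and the Bethe lattice when only energy-lowering moves are kept (Krapivsky 1994, Majumdar & Sire 1993, Privman 1992). That restricted model freezes in any dimension, by the energy-counting argument of Nanda et al. (2000). With energy-conserving moves included, the blocked states of the chain are also well understood (Ben-Naim & Krapivsky 1998, De Smedt et al. 2003). For $d>1$ the evidence has come from numerical and approximate studies (Alcaraz et al. 1986, Levy et al. 1982, Meakin & Reich 1982, Palmer & Frisch 1985), and we know of no earlier proof.

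The difficulty is that energy-conserving moves need never stop. Atoms slide along facets, gaps run along filaments, and an isolated L-shaped trimer rotates forever. Energy counting does not limit such activity. Indeed, for spin-flip dynamics on the same lattice, started from fair coin tosses, every spin flips infinitely often (Nanda et al. 2000).

The new ingredient is a local conservation law. We construct a coarse-grained spin field which an exchange can alter only when the energy can be lowered nearby. We then combine this law with the energy counting of Nanda et al. (2000). The geometric argument is specific to two dimensions, and $d\ge3$ remains open.

## MODEL AND RESULTS

### *Exchange Dynamics*

The lattice is $\mathbb Z^2$, or an $L\times L$ torus with $L\ge30$. Each site carries a spin $\sigma(x)=\pm$. We call $+$ sites *particles* and $-$ sites *holes*. The energy counts unlike nearest-neighbor bonds.

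Let $n(x)$ be the number of neighbors of $x$ with the same spin as $x$. Exchanging unlike neighbors $x,y$ changes the energy by

$$\Delta=2\,[\,n(x)+n(y)-3\,].\tag{1}$$

The exchange is *downhill* if $\Delta<0$, *neutral* if $\Delta=0$, and forbidden if $\Delta>0$. Allowed exchanges occur at rates $r(\Delta)\in[\lambda,1]$, with $\lambda>0$. The Metropolis and heat-bath rules are both included.

The process $\sigma_t$ is built in the standard way (Liggett 1985). Each bond has an independent rate-one Poisson clock with uniform marks in $[0,1]$, and an allowed exchange is made at a ring whose mark is at most $r(\Delta)$.

The initial law is assumed translation invariant. The density $p=P(\sigma_t(0)=+)$ is then constant in time. We denote by $e(t)$ the expected number of unlike bonds per site. It is nonincreasing, with limit $e(\infty)$.

### *The Domain Field*

The following terms apply to sites of either spin.

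- A site is *loose* if $n\le1$, and a *leaf* if $n=1$.
- A site is a *hook* if $n=2$, its two like neighbors form a right angle at it, and at least one of them is a leaf.
- A site is *light* if it is loose or a hook.

A plaquette is a $2\times2$ block of sites. Let $T^-$ be the union of the plaquettes in which every particle is light. Let $T^+$ be the union of those in which every hole is light.

A site $z$ is *firm* if it belongs to $T^{\sigma(z)}$ or has at least two neighbors in $T^{\sigma(z)}$. The *domain field* is

$$\Phi(z)=\begin{cases}\ \ \sigma(z)&\text{if $z$ is firm},\\ -\sigma(z)&\text{otherwise.}\end{cases}$$

Thus $\Phi$ agrees with $\sigma$ on every uniform plaquette, but erases, for instance, an adatom on a facet or an isolated filament. It is odd under spin reversal. The value $\Phi(z)$ depends only on the spins in $B_4(z)$, where $B_R(z)$ is the box of side $2R+1$ centered at $z$. We write $\Phi_t$ for the domain field of $\sigma_t$.

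### *Statement of the Results*

**Theorem.** *There is a finite constant $C$, depending only on $\lambda$, such that the following hold.*

*(i) The expected number of changes of $\Phi_t(0)$ after time $t_0$ is at most $C\,[e(t_0)-e(\infty)]$. In particular, $\Phi_t$ converges almost surely at every site to a limit $\Phi_\infty$.*

*(ii) For all $t\ge t_0\ge 0$,*
$$P\big(\sigma_t(0)\ne\sigma_{t_0}(0)\big)\le C\,e(t_0).$$

*(iii) On $\mathbb Z^2$, if the initial law is ergodic and $0<p<1$, then $e(\infty)>0$.*

*(iv) On $\mathbb Z^2$, if the initial spins are independent with $p=1/2$, then*
$$\lim_{|z|\to\infty}\ \sup_{t\ge0}\ \big|E[\Phi_t(0)\Phi_t(z)]\big|=0,$$
*and a positive fraction of the spins $\sigma_t(z)$ flip only finitely many times.*

Part (i) is the freezing of the domain structure. Part (iii) excludes phase separation, since the length scale $1/e(t)$ stays bounded.

Part (ii) also applies to any deterministic initial state on the torus, after a uniformly random translation. If that state has $H$ unlike bonds, the expected number of sites differing from their initial values is at most $CH$, uniformly in $t$ and $L$.

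## GEOMETRY OF NEUTRAL EXCHANGES

### *Stable Configurations*

A configuration is *stable at $x$* if no sequence of allowed exchanges inside $B_{10}(x)$ contains a downhill exchange. Neutral exchanges inside that box are reversible and preserve stability. Our aim is the following conservation law.

**Proposition.** *An allowed exchange does not change $\Phi$ at any site, provided the configuration is stable at both ends of the bond.*

The lemmas below concern stable configurations. Each uses only exchanges within distance 3 of the site considered, and will be applied only to sites in $B_4(x)$. All the moves therefore stay inside $B_{10}(x)$, and we omit further mention of the box. Moves are used only as tests. Conclusions always refer to the configuration before the test.

Suppose a particle $z$ is adjacent to a hole $s$, and $s$ has $k$ particle neighbors other than $z$. By (1), moving $z$ to $s$ has $\Delta=2[n(z)-k]$. Stability thus requires $k\le n(z)$. For leaves this gives a rule that we use throughout.

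**Rule.** *A hole $s$ adjacent to a leaf particle has at most one other particle neighbor. If it has one, the leaf can move to $s$, where it is again a leaf in a stable configuration.*

### *Leaves*

**Lemma 1.** *A loose particle $z$, and each hole adjacent to it, lies in a plaquette containing no particle other than $z$. These sites therefore belong to $T^-$.*

*Proof.* If $n(z)=0$, no neighbor of $z$ touches another particle, and all four plaquettes at $z$ serve.

Otherwise take $z=(0,0)$, attached to $(0,-1)$. By the Rule at $(0,1)$, one of $(\pm1,1)$ is empty. The corresponding upper plaquette serves for $z$ and $(0,1)$.

Consider the hole $(1,0)$. If $(1,1)$ is empty, the upper right plaquette serves. If $(1,1)$ is occupied, then $(2,0)$ and $(1,-1)$ are empty, and we move $z$ to $(1,0)$. The hole $(1,-1)$ touches the particle $(0,-1)$, so $(2,-1)$ is empty. Hence the plaquette $\{(1,0),(2,0),(1,-1),(2,-1)\}$ is empty. The hole $(-1,0)$ is treated by reflection. ∎

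### *Straight Ends*

Now let $w=(0,0)$ be a particle with exactly two particle neighbors: a leaf $\ell=(0,1)$, and a site $g$. Up to reflection, $g=(0,-1)$ or $g=(1,0)$. Put

$$a=(-1,0),\qquad b=(0,-1),\qquad c=(-1,-1),\qquad h=(-1,1).$$

The sites $a$ and $h$ are holes. Call a site *covered* if it lies in a plaquette that contains neither $w$ nor $\ell$, and all of whose particles are loose. Covered sites belong to $T^-$.

For either position of $g$, we have

$$(-2,1)\text{ occupied}\ \Rightarrow\ (-2,0)\text{ empty},\qquad\quad (-2,0)\text{ empty}\ \Rightarrow\ a\text{ covered}.\tag{2}$$

Indeed, suppose $(-2,1)$ is occupied, and move $\ell$ to $h$. The hole $a$ touches $w$, so $(-2,0)$ and $c$ are empty, and the leaf moves on to $a$. The hole $(-2,0)$ touches $(-2,1)$, so $(-2,-1)$ is empty. Thus the plaquette

$$K_a=\{a,\ c,\ (-2,0),\ (-2,-1)\}$$

is empty. If instead $(-2,1)$ and $(-2,0)$ are both empty, they form an empty plaquette with $a$ and $h$. This proves (2).

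**Lemma 2.** *If $g=(0,-1)$ and $\ell$ can make a neutral move, both holes $(\pm1,0)$ are covered.*

*Proof.* By reflection it suffices to treat $a$. By (2) we may assume that $(-2,0)$ is occupied and $(-2,1)$ is empty.

Move $\ell$, so that $w$ becomes a leaf. By the Rule, $c$ is empty and $w$ can move to $a$. The hole $c$ touches $g$, so $(-2,-1)$ is empty. The particle $(-2,0)$ is therefore loose in the original configuration, and the plaquette $\{a,h,(-2,0),(-2,1)\}$ covers $a$. ∎

### *Hooks*

When $g=(1,0)$, the particle $w$ is a hook and $b$ is a hole. The notation is shown below. Dots and stars mark sites whose spins are not specified.

```
 row  1:    .    h    ℓ    .
 row  0:    .    a    w    g
 row -1:    .    c    b    .
 row -2:    .    *    .    *
 column:   -2   -1    0    1
```

Call the hook *forked* if $c$, $(0,-2)$ and $(1,-1)$ are holes, while the starred sites $(\pm1,-2)$ are particles that are not loose.

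**Lemma 3.** *(a) A hook particle and its two hole neighbors belong to $T^-$.*

*(b) If the hook is not forked, each hole among $a,b,c$ either is covered, or has exactly two hole neighbors, each of which is covered or equals $h$.*

*Proof.* The hole $(1,1)$ touches $g$, so we can move $\ell$ there. This makes $w$ a leaf. All moves of $w$ below start from that state.

*The site $b$.* By the Rule, at most one of $c$, $(0,-2)$, $(1,-1)$ is occupied. Define

$$K_b=\{b,\ c,\ (0,-2),\ (-1,-2)\},\qquad K_b'=\{b,\ (1,-1),\ (0,-2),\ (1,-2)\}.$$

1. Suppose $c$ is occupied. Move $w$ to $b$. The hole $(1,-1)$ touches $g$, so $(1,-2)$ and $(2,-1)$ are empty. Then $K_b'$ is empty and covers $b$.

2. Suppose $(0,-2)$ is occupied. As in case 1, $(1,-2)$ and $(2,-1)$ are empty. Move $w$ on from $b$ to $(1,-1)$. The hole $(1,-2)$ touches $(0,-2)$, so $(2,-2)$ is empty. Hence $(1,-1)$ is covered. The hole neighbors of $b$ are $(1,-1)$ and $c$.

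3. Suppose $(1,-1)$ is occupied. If $(-1,-2)$ is empty, $K_b$ covers $b$. Otherwise move $w$ to $b$. The hole $(0,-2)$ touches $(-1,-2)$, so $(1,-2)$ and $(0,-3)$ are empty, and $w$ moves on to $(0,-2)$. The hole $(1,-2)$ touches $(1,-1)$, so $(1,-3)$ is empty. Hence $(0,-2)$ is covered. The hole neighbors of $b$ are $(0,-2)$ and $c$.

4. Suppose all three are empty. Then $K_b$ or $K_b'$ covers $b$, unless the hook is forked.

*The site $a$.* By (2), $a$ is covered unless $(-2,0)$ is occupied. In the latter case the Rule shows that the hole neighbors of $a$ are $h$ and $c$.

*The site $c$, when it is a hole.* Suppose $(-2,-1)$ is empty. The only possible particle in $K_a$ is then $(-2,0)$, which is loose by (2), so $c$ is covered. Suppose $(-1,-2)$ is empty. The only possible particle in $K_b$ is then $(0,-2)$, which is loose by case 2, so again $c$ is covered.

If the hole $c$ is covered, the statements above give (b). If it is not, both $(-2,-1)$ and $(-1,-2)$ are occupied, and the hole neighbors of $c$ are $a$ and $b$. The leaf $w$ cannot move to $a$ or $b$, because the Rule would then fail at $c$. Hence neither $a$ nor $b$ has a particle neighbor other than $w$. So $a$ is covered by (2), and $b$ falls under case 4. This proves (b).

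For (a), all particles in the plaquette $\{w,\ell,h,a\}$ are light. If $c$ is empty, the same holds for $\{w,a,b,c\}$. If $c$ is occupied, $b$ is covered by case 1. ∎

## CONSERVATION OF THE DOMAIN FIELD

We now prove the Proposition. By stability the exchange is neutral, so by (1) one of its two sites is loose. By spin reversal we may take that site to be a particle $x$, which moves to the hole $y$.

Let $\sigma$ and $\sigma'$ be the configurations before and after the move. The particle $y$ is loose in $\sigma'$, and the reverse move is of the same kind. A site is a *common* particle, or a *common* hole, if it is such in both configurations.

### *Common Particles and the Exchanged Sites*

Let $\rho$ be $\sigma$ with the particle $x$ deleted. Equivalently, $\rho$ is $\sigma'$ with $y$ deleted.

No hole $s$ adjacent to $x$ is light in $\sigma$. Indeed, $s$ has at most one other particle neighbor, so $n(s)\ge2$. If $n(s)=2$, then $x$ is a leaf and can move to $s$. The Rule, applied there, shows that both hole neighbors of $s$ have $n\ge3$ in $\sigma$. So $s$ is not a hook.

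In $\rho$, the hole $x$ and its hole neighbors all have $n\ge3$, so they are not light either. The holes adjacent to $x$ are leaves in neither configuration, and all other holes of $\sigma$ keep their neighbors. Thus $\sigma$ and $\rho$ have the same light holes.

A plaquette containing $x$, or a hole adjacent to $x$, contains a hole that is not light, both in $\sigma$ and in $\rho$. It follows that $T^+(\sigma)=T^+(\rho)$, and that this set contains neither $x$ nor its hole neighbors. The same argument applies to $y$ in $\sigma'$. Hence $T^+(\sigma)=T^+(\sigma')$, and $\Phi$ is unchanged at every common particle.

The particle $x$ is not firm in $\sigma$, since neither it nor its three or more hole neighbors lie in $T^+$. In $\sigma'$ the site $x$ is a hole adjacent to the loose particle $y$, so it is firm by Lemma 1. Thus $\Phi(x)=-$ in both configurations. By symmetry, so is $\Phi(y)$.

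It remains to treat common holes. By reversibility, it suffices to show that a common hole which is firm in $\sigma'$ is firm in $\sigma$. Write $T=T^-(\sigma)$ and $T'=T^-(\sigma')$.

### *Particles That Become Light*

Call a common particle *new* if it is light in $\sigma'$ but not in $\sigma$. If $n(x)=0$, there are none. Otherwise let $u$ be the particle to which $x$ is attached in $\sigma$. It is the only common particle that loses a neighbor in the move.

A new particle $w$ is of one of three types.

- **(A)** $w=u$, and its particle neighbors in $\sigma$ are exactly $x$ and the site opposite to $x$.
- **(B)** $w=u$, and $w$ is a hook in $\sigma'$.
- **(C)** $w$ is a hook in $\sigma'$ with leaf $u$, and has the same two particle neighbors in $\sigma$.

To see this, suppose first that $w=u$ is loose in $\sigma'$. It has $n=2$ in $\sigma$ and is not a hook there, which gives (A). If $w=u$ is not loose in $\sigma'$, we have (B).

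Now suppose $w\ne u$. Then $w$ is not loose in $\sigma'$, and so is a hook there. It is not adjacent to $y$, since otherwise it would be loose in $\sigma$. Its leaf must therefore have a second particle neighbor in $\sigma$. This forces the leaf to be $u$, which gives (C).

For types (B) and (C) we use the coordinates of Lemma 3 for the hook $w$ in $\sigma'$. In (B), $x$ is $a$ or $b$. In (C), $\ell=u$ and $x$ is $h$ or $(0,2)$. The site $(1,1)$ is excluded because it touches both $\ell$ and $g$.

**Lemma 4.** *A new particle of type (B) or (C) is not forked in $\sigma'$.*

*Proof.* Suppose it is. The sites $(\pm1,-2)$ are not loose in $\sigma'$, so they differ from $y$ and are common particles. The sites $c$ and $(0,-2)$ are common holes. No leaf can then occupy $b$, because the Rule would fail at $(0,-2)$.

Work first in $\sigma$. A leaf at $h$ can move to $a$, which touches $w$. A leaf at $a$ can move to $c$, which touches $(-1,-2)$. From $c$ it can move to $b$, which touches $w$. This rules out $x=h$, $x=a$ and $x=b$.

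There remains $x=(0,2)$, for which we work in $\sigma'$. The hole $(0,2)$ touches $y$, so the leaf $\ell$ can move there. The particle $w$ is then a leaf and can move to $(0,1)$. Now $(0,0)$, $(1,1)$ and $(1,-1)$ are empty, so $g$ is loose.

The hole $(1,-1)$ touches $(1,-2)$. Stability therefore requires that $g$ be a leaf, attached to $(2,0)$, and that $(2,-1)$ be empty. Move $g$ to $(1,-1)$.

In $\sigma'$ the particle $(1,-2)$ is not loose, although $(1,-1)$ and $(0,-2)$ are empty. Hence $(2,-2)$ is occupied. The hole $(2,-1)$ thus touches both $(2,0)$ and $(2,-2)$, contrary to the Rule. ∎

### *Common Holes*

Call a common hole $z$ *safe* if either of the following holds:

- $z\in T$;
- $z$ has at least two neighbors in $T$, and every common hole adjacent to $z$ is in $T$.

Safe holes are firm in $\sigma$.

**Lemma 5.** *Let $w$ be new. Every common hole adjacent to $w$ is safe. So is every common hole of a plaquette $Q\ni w$ whose particles in $\sigma'$ are all light in $\sigma'$.*

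*Proof.* For type (A), Lemma 2 applied to $\sigma$ puts both hole neighbors of $w$ in $T$.

For types (B) and (C), a plaquette that covers a site in $\sigma'$ avoids $w$ and $\ell$, and hence avoids $u$. Its particles in $\sigma$ are therefore loose in $\sigma$. So sites covered in $\sigma'$ belong to $T$.

Also $h\in T$. In type (B), $\ell$ is still a leaf in $\sigma$, and Lemma 1 applies. In type (C), either $h=x$ and Lemma 1 applies, or $x=(0,2)$ and Lemma 2 applies to $u$ in $\sigma$.

Lemmas 3(b) and 4 now show that every common hole among $a,b,c$ is safe. This proves the first assertion.

For the second, only a common hole $z\in Q$ diagonal to $w$ remains. Consider the other two sites of $Q$.

- If one of them is $x$, then $z\in T$ by Lemma 1.
- If one of them is $y$, Lemma 1 in $\sigma'$ gives a plaquette through $z$ with no particle other than $y$. In $\sigma$ it has no particle other than $x$, so $z\in T$.
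- If one of them is a common particle, that particle is new or is light in $\sigma$. In the first case $z$ is safe by the first assertion. In the second, $z\in T$ by Lemmas 1 and 3(a).
- If both are common holes, $w$ has two hole neighbors at a right angle in $\sigma$. This is possible only for type (C), and then $z=c$, which is safe. ∎

We can now finish the proof of the Proposition. The sites $x$ and $y$ belong to $T$ by Lemma 1. A plaquette whose particles are light in $\sigma'$, and which contains no new particle, has all its particles light in $\sigma$. By Lemmas 1, 3(a) and 5, we conclude that

$$\text{every site of }T'\setminus T\text{ is a new particle or a safe common hole.}\tag{3}$$

Let $z$ be a common hole that is firm in $\sigma'$. If $z\in T'$, it is safe by (3). Otherwise $z$ has two neighbors in $T'$, and there are three possibilities.

- Both neighbors are in $T$. Then $z$ is firm in $\sigma$.
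- One is a new particle. Then $z$ is safe by Lemma 5.
- One is a safe hole outside $T$. Then $z\in T$, by the definition of a safe hole.

In every case $z$ is firm in $\sigma$. The Proposition is proved. ∎

## LARGE-TIME BEHAVIOR

### *Energy Dissipation*

Let $N(t_0,t)$ be the expected number of downhill exchanges during $[t_0,t]$ on the two bonds joining the origin to $(1,0)$ and $(0,1)$. By translation invariance, $de/dt$ is the sum over these two bonds of the expected exchange rate multiplied by $\Delta$. Downhill exchanges have $\Delta\le-2$, so

$$N(t_0,t)\le\tfrac12\,[e(t_0)-e(t)].\tag{4}$$

This is the energy-counting bound of Nanda et al. (2000), written for exchanges.

Let $U(t)$ be the probability that $\sigma_t$ is not stable at the origin. On that event, some sequence of allowed exchanges in $B_{10}(0)$ ends with a downhill one. A shortest such sequence has at most $2^{441}$ steps, and it depends only on the spins in $B_{11}(0)$.

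Suppose that during $[t,t+1]$ the clocks of this sequence ring in the prescribed order, with marks at most $\lambda$, and that there are no other rings on bonds meeting $B_{11}(0)$. Then the sequence is carried out. Given $\sigma_t$, this has probability at least some $q=q(\lambda)>0$. Since $B_{10}(0)$ has 441 sites, (4) gives

$$q\,U(t)\le441\,N(t,t+1)\le\tfrac{441}{2}\,[e(t)-e(t+1)].$$

Integrating, and using that $e$ is nonincreasing, we obtain

$$\int_{t_0}^\infty U(t)\,dt\le\frac{441}{2q}\int_{t_0}^{t_0+1}[e(t)-e(\infty)]\,dt\le\frac{441}{2q}\,[e(t_0)-e(\infty)].\tag{5}$$

Call an exchange *irregular* if the configuration just before it fails to be stable at one or both ends of the bond. On a given bond, irregular exchanges occur at expected rate at most $2U(t)$. By (5), each bond almost surely has only finitely many.

### *Proof of the Theorem*

*Part (i).* By the Proposition, $\Phi_t(0)$ changes only at an irregular exchange on a bond meeting $B_4(0)$. There are at most 324 such bonds, so (5) gives the stated bound.

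*Part (ii).* If $\Phi_t(0)\ne\sigma_t(0)$, the plaquette with lower left corner at the origin is not uniform. It then has at least two unlike bonds. Its expected number of unlike bonds is $2e(t)$, so

$$P\big(\Phi_t(0)\ne\sigma_t(0)\big)\le e(t).\tag{6}$$

Using (6) at times $t_0$ and $t$, together with part (i), we get

$$P\big(\sigma_t(0)\ne\sigma_{t_0}(0)\big)\le e(t_0)+e(t)+C\,[e(t_0)-e(\infty)]\le(C+2)\,e(t_0).$$

Enlarging $C$ gives (ii).

*Part (iii).* Suppose $e(\infty)=0$. By (i) and (6), $\sigma_t(z)\to\Phi_\infty(z)$ in probability for each $z$. Consequently $\Phi_\infty$ almost surely has no unlike bonds, and $P(\Phi_\infty(0)=+)=p$.

The event $\{\Phi_\infty\equiv+\}$ therefore has probability $p$. It is a translation-invariant event of the initial spins and the clocks. Their joint law is ergodic, being the product of an ergodic law and a mixing one. Hence $p\in\{0,1\}$, a contradiction.

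*Part (iv).* The joint law of the initial spins and clocks is now mixing, and $E\,\Phi_t(0)=0$ by spin reversal. The map $t\mapsto\Phi_t(0)$ is continuous in $L^2$, since the rates are bounded. By (i) it converges in $L^2$ as $t\to\infty$, so its range is totally bounded. Applying mixing to a finite $\varepsilon$-net of that range gives the uniform decay of correlations.

Next, call $z$ a *corner* if at least two of its neighbors have a value of $\Phi_\infty$ different from $\Phi_\infty(z)$. We claim that the spin at a corner flips only finitely often.

After a finite time, $\Phi_t$ has reached its limit at $z$ and its neighbors, and no irregular exchange involves $z$. In a later exchange involving $z$, that site would be loose in a stable configuration, either just before or just after the move. Suppose it is a loose particle, the other case being symmetric. We showed above that then $\Phi(z)=-$. By Lemma 1, its three or more hole neighbors also have $\Phi=-$. This is impossible at a corner, which proves the claim.

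It remains to show that corners have positive density. Otherwise there are almost surely none. Every plaquette then has either no unlike bonds of $\Phi_\infty$, or exactly two opposite ones. Each interface of $\Phi_\infty$ is thus an infinite straight line, with constant signs along both sides.

Consider the event that $\Phi_\infty(k,0)=+$ and $\Phi_\infty(k,1)=-$ for all $k$. It is invariant under horizontal shifts, which are mixing, so its probability is 0 or 1. Its spin reversal is disjoint from it and equally likely, so the probability is 0. The same holds for every horizontal or vertical line.

Hence $\Phi_\infty$ is constant in space. This contradicts ergodicity and spin-reversal symmetry. Corners therefore have positive probability, and positive density by the ergodic theorem. ∎

### *Open Problems*

The constant $C$ obtained here is very large. The proof gives neither a numerical value of $e(\infty)$ nor a rate of approach to it. Part (iii) concerns the infinite lattice, and does not interchange the limits $t\to\infty$ and $L\to\infty$.

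The dissipation estimate (5) holds in every dimension, with other constants. Freezing for $d\ge3$ would therefore follow from a local field that agrees with $\sigma$ inside large uniform blocks and is conserved by exchanges in stable configurations. In $d\ge3$ both partners of a neutral exchange can have two or more like neighbors, and the analysis of leaves no longer suffices. Whether such a field exists there is unknown.
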